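\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\GL}{\mathrm{GL}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Area}{Area}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}\par\nopagebreak}

\title[Orbit closures in the principal hyperelliptic locus]{Orbit Closures in the Hyperelliptic Locus of the Principal Stratum}
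\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every genus greater than two, the $\GL(2,\R)$ orbit of a hyperelliptic translation surface with simple zeros is closed, dense in the hyperelliptic locus, or made up of branched covers. The only possible exceptions have three-dimensional closures defined over $\Q(\sqrt5)$.
\end{abstract}
\maketitle

\section{Introduction}

Closures of $\GL(2,\R)$ orbits of translation surfaces are linear in period coordinates, by Eskin-Mirzakhani~\cite{EM} and Eskin-Mirzakhani-Mohammadi~\cite{EMM}. McMullen~\cite{Mc} classified them in genus two. In higher genus, Apisa~\cite{Ap18,Ap19} proved that an orbit in $\mathcal H^{hyp}(2g-2)$ or $\mathcal H^{hyp}(g-1,g-1)$ that is neither closed nor dense consists of branched covers. These two components contain only the most special one-forms on hyperelliptic curves. We treat the general ones. Let $\cL_g$ be the locus of pairs $(X,\omega)$ where $X$ is hyperelliptic of genus $g$ and $\omega$ has simple zeros. It has dimension $3g-1$ and is open and dense in the Hodge bundle over the hyperelliptic curves.

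\begin{thm}\label{T1}
Let $g>2$, let $(X,\omega)\in\cL_g$, and let $\M$ be its orbit closure. One of the following holds.
\begin{enumerate}
\item The orbit is closed.
\item The orbit is dense in $\cL_g$.
\item $(X,\omega)$ is a translation cover of a surface of lower genus.
\item $\M$ has dimension three and field of definition $\Q(\sqrt5)$, and on every surface in $\M$ the one-form shares a zero with its Galois conjugate eigenform.
\end{enumerate}
\end{thm}

We know of no surface for which the fourth alternative is needed, but we have not been able to remove it. It arises from the multiplicative relation between the golden ratio $\phi$ and $1+\phi$. This field is already exceptional in genus two, where the golden eigenform locus has an unexpected periodic point~\cite{KM}. We do not classify the closed orbits, and we do not treat multiple zeros.

The closest earlier extension of \cite{Ap18,Ap19} is Apisa~\cite{Ap21}, which classifies orbit closures of rank at least two when the quotient sphere has at most two zeros, and leaves rank one aside. In $\cL_g$ the sphere has $g-1$ zeros. Orbit closures of rank at least $g/2+1$ were classified by Apisa-Wright~\cite{AW}. In rank one, Ygouf~\cite{Yg} studied two strata in genus three, and Lee~\cite{Lee} classified algebraically primitive Teichm\"uller curves in $\mathcal H^{hyp}(g-1,g-1)$.

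The main content of Theorem~\ref{T1} is the three-dimensional case. The new difficulty is that different zeros may move at different speeds under rel. We expand a Galois conjugate of $\omega$ near a surface with infinitely tall cylinders, and use an induction over the tree of cylinders to build a map to a genus two surface. As in~\cite{Ap19}, we follow rel through the collapse of cylinders. Lemma~\ref{L:rel} is a form of Pirola's rigidity of hyperelliptic curves in abelian varieties~\cite{Pi}. Lemma~\ref{L:const} is modelled on the use of the Harder-Narasimhan filtration by Yu-Zuo~\cite{YZ} and Bainbridge-Habegger-M\"oller~\cite{BHM}, with degrees replaced by a subharmonicity argument of the kind used by Filip~\cite{Fi1}. Lemma~\ref{L:mean} uses the symmetry of hyperelliptic iterated integrals, as in Harris~\cite{Ha}.

\section{Background}

Orbits are taken under the identity component of $\GL(2,\R)$. A translation surface is \emph{primitive} if it admits no translation covering map of degree greater than one.

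\begin{ass}\label{A1}
$\M$ is the orbit closure of a primitive surface in $\cL_g$, so primitive surfaces are dense in $\M$. We pass to a smooth connected finite cover of $\M$ that carries a universal curve with labelled zeros and Weierstrass points. The hyperelliptic involution is $J$.
\end{ass}

For a holomorphic one-form $\alpha$, let $f_\alpha$ be its multivalued primitive based at a Weierstrass point, and let $u=f_\omega$. No zero of $\omega$ is a Weierstrass point. At a zero $z$, choose a coordinate $\zeta$ with $u-u(z)=\zeta^2$ and write $\alpha=(a_z(\alpha)+O(\zeta))\,d\zeta$. Then $a_z(\alpha)^2=2\Res_z\alpha^2/\omega$.

Let $p$ be the projection from relative to absolute cohomology. The \emph{rank} of $\M$ is $\frac12\dim p(T\M)$. A \emph{rel vector} is an element of $T\M\cap\ker p$. We record it by the \emph{velocities} $v_z$, the derivatives of the $u(z)$. Thus $v_{Jz}=-v_z$, and Weierstrass points have velocity zero. The space of rel vectors is constant on $\M$, and its dimension is the \emph{rel}.

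\begin{lemma}[Wright~\cite{Wfield}, Filip~\cite{Fi1,Fi2}]\label{L:Filip}
$\M$ is algebraic, and its linear equations are defined over a smallest field $\bk$, which is a totally real number field. The Galois conjugates $H_\sigma$ of $H_{id}=p(T\M)$, for $\sigma:\bk\to\R$, are orthogonal sub-variations of Hodge structure. They are the eigenspaces of real multiplication on a factor of the Jacobian.

If $b_z\in\bk$ and $\sum b_zv_z=0$ for all rel vectors $v$, then there is a locally constant $\gamma\in H_1(X;\Q)$ with $\sum\sigma(b_z)f_\alpha(z)=\int_\gamma\alpha$ for all $\sigma$ and all $\alpha\in H^{1,0}_\sigma$. In particular $H^{1,0}_{id}\subset T\M$.
\end{lemma}

\begin{lemma}[Wright~\cite{Wcyl}, Mirzakhani-Wright~\cite{MW1}]\label{L:cyl}
Suppose that $\M$ has rank one. If $\bk=\Q$, then $\M$ consists of torus covers. A surface in $\M$ with a horizontal cylinder is horizontally periodic, and ratios of circumferences of parallel cylinders take finitely many values on $\M$. The complex moduli of the horizontal cylinders may be varied within $\M$ along the smallest subspace defined over $\Q$ that contains the vector of moduli.
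\end{lemma}

\begin{defn}
Fix a rel vector $v$, and let $t$ parametrize the corresponding line in $\M$. On the total space of this family, let $D=d/\omega$ be the derivative along the fibers and let $T$ be the $t$-derivative with $u$ fixed. The latter is well defined because absolute periods are constant. Near a zero $z$, the $t$-derivative with $\zeta$ fixed is
\[ \delta=T+v_zD, \]
and it preserves holomorphic functions.
\end{defn}

The form $d(Tf_\alpha)$ represents the Gauss-Manin derivative $\nabla\alpha$. By the bilinear relations, its cup product with a holomorphic form $\beta$ is a fixed nonzero multiple of
\begin{equation}\label{E:B}
B_v(\alpha,\beta):=\sum_z v_z\,a_z(\alpha)a_z(\beta).
\end{equation}

\begin{lemma}\label{L:wave}
If families of holomorphic forms satisfy $\nabla^2\alpha=\nabla\beta+\beta'$ at some $t$, then at that time
\[ (T^2f_\alpha-Tf_\beta-f_{\beta'})\,\omega=dR, \]
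where $R$ is a $J$-invariant function with poles only at zeros of $\omega$, and $R-v_z^2\alpha/\omega$ is holomorphic at each zero $z$.
\end{lemma}
\begin{proof}
The function in parentheses is single-valued and odd, so the left side descends to the sphere $X/J$. Near $z$ it equals
\begin{equation}\label{E:local}
v_z^2\,d(\alpha/\omega)+(\delta^2f_\alpha-\delta f_\beta-f_{\beta'})\,\omega-2v_z\,d(\delta f_\alpha)+v_z\beta .
\end{equation}
All terms but the first are holomorphic. There are no residues, so the form is exact.
\end{proof}

\section{Reduction to dimension three}

\begin{prop}\label{P:rank}
If $\M$ has rank $r\ge2$, then $\M=\cL_g$.
\end{prop}
\begin{proof}
By Mirzakhani-Wright~\cite[Theorem 1.1]{MW2}, an orbit closure of rank $g$ is a component of a stratum or a hyperelliptic locus. So it suffices to show that $r=g$. Let $U=H^{1,0}_{id}$. The zeros are simple, so $U$ is the kernel of the derivative of $\M\to\M_g$. Hence the fibers of this map are locally open subsets of $U$.

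\step{Step 1: On a primitive surface, $U=\{P(x)\omega_0:\deg P<r\}$ for a one-form $\omega_0$ and a function $x$ of degree two}

For $\beta\in U$, the second derivative of the periods of $(X,\omega+\epsilon\beta)$ is the rel vector $-\frac12(a_z(\beta)^2)$. By polarization, $a(\alpha)a(\beta)$ is a rel vector for all $\alpha,\beta\in U$. Here $a(\alpha)\in\C^{g-1}$ lists $a_z(\alpha)$ at one zero of each conjugate pair, and products are taken coordinatewise.

The kernel of $a$ is $\C\omega$. So both $a(U)$ and the annihilator $V$ of $a(U^\perp)$ have dimension $r-1$. Since $H_{id}$ is flat, \eqref{E:B} gives $v\cdot a(U)\subset V$ for each rel vector $v$. Choose $\beta\in U$ that is nonzero on the set $Z$ of zeros that are not base points of $U$. Then $V=a(\beta)^2a(U)$. Taking $v=a(\alpha)a(\beta)$ shows that $a(U)/a(\beta)$ is a unital algebra of functions on $Z/J$. It therefore consists of the functions constant on the blocks of a partition into $r-1$ blocks. Moreover, every rel vector is proportional to $a(\beta)^2$ on each block. The space of rel vectors is real, so $a_z(\beta)^2/a_{z'}(\beta)^2$ is real within a block.

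This holds for an open set of $\omega\in U$. So the image of $X$ in $\mathbb P(U^*)$ has degree $r-1$ and is a rational normal curve. Thus $U=\{P(x)\,y\,dx:\deg P<r\}$ for some functions $x,y$, and the blocks are fibers of $x$. Within a block, $a_z(\beta)^2$ is proportional to $y(z)$. The branches of $y$ over the $x$-line therefore have real, hence constant, ratios. These ratios form a finite group, so they are $\pm1$ and $y^2\in\C(x)$. As $\omega$ is defined over $\C(x,y)$, primitivity implies that $x$ has degree two.

\step{Step 2: $r=g$}

Otherwise $U$ has a base point $z_0$. Let $v=a(\beta)^2$, so that $v_{z_0}=0$. Choose a section $\alpha$ of $U$ such that, at $t=0$, the function $\alpha/\omega$ has degree one on the sphere, with its pole at $z_1\in Z$. The form $B_v$ is nondegenerate on $U/\C\omega$. So sections of $U$ and their first derivatives span the symplectic complement of $\omega$ in $H_{id}$, which contains $\nabla^2\alpha$. Lemma~\ref{L:wave} applies, and $dR=v_{z_1}^2d(\alpha/\omega)$ does not vanish at $z_0$. But \eqref{E:local} does vanish there.
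\end{proof}

Rank one and rel zero means that the orbit is closed. We therefore make the following assumption for the rest of the paper.

\begin{ass}\label{A2}
$\M$ has rank one and positive rel. By primitivity $\bk\neq\Q$. Fix an embedding $\sigma\ne id$, written $c\mapsto c^\sigma$. If $\bk$ properly contains $\Q(\sqrt5)$, choose $\sigma$ to fix $\sqrt5$. Let $\eta$ be a local holomorphic generator of $H^{1,0}_\sigma$, and put
\[ f=f_\eta,\qquad \rho=\eta/\omega,\qquad a_z=a_z(\eta),\qquad\theta_v=B_v(\eta,\eta). \]
A zero $z$ is \emph{polar} if $a_z$ is not identically zero on $\M$.
\end{ass}

Let $x_z=\zeta^{-1}+O(\zeta)$ be the degree one function on the sphere with its pole at $z$. Since $\nabla\eta\in H_\sigma$, the functional $B_v(\eta,\cdot)$ kills the Hodge orthogonal complement of $\eta$. Evaluating it on $x_z\omega$ gives
\begin{equation}\label{E:proj}
4v_za_z\|\eta\|^2=\theta_v\,\langle x_z\omega,\eta\rangle .
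\end{equation}

\begin{lemma}\label{L:rel}
$\M$ has rel one, and some polar zero has nonzero velocity.
\end{lemma}
\begin{proof}
If the rel is at least two, then at a generic point some $v\ne0$ has $\theta_v=0$. By \eqref{E:proj}, $v$ vanishes at all polar zeros. So it suffices to rule out such a $v$. Along its line $\theta_v=0$, so $\eta$ can be scaled to be flat. Then $Tf=\delta f-v_z\rho$ is single-valued, holomorphic and odd, hence zero. At a zero with $v_z\neq0$, each $D^j\rho=v_z^{-j}\delta^j\rho$ is holomorphic, so $\rho$ is a function of $\zeta^2$. Hence $\C(\rho,D\rho)$ is a proper subfield of $\C(X)$. The form $\omega=d\rho/D\rho$ is defined over it, contradicting primitivity.
\end{proof}

Scale $v$ so that $v_{z_0}=1$ at a polar zero $z_0$. All velocities then lie in $\bk$. Write $\theta=\theta_v$.

\begin{lemma}\label{L:const}
Each $a_z^2/\theta$ is constant on $\M$. There is a constant $c>0$ such that $|\theta|\ge c\,r\|\eta\|^2/\Area(\omega)$, where $r$ is the length of the shortest saddle connection between zeros.
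\end{lemma}
\begin{proof}
By \eqref{E:proj}, $a_{z_0}/\theta$ is locally bounded. So $F=a_{z_0}a_z/\theta$, which is defined up to sign, is holomorphic on $\M$. It is unchanged by scaling $\omega$ or $\eta$.

The function $x_z$ is univalent on $|\zeta|^2<r/2$. By Koebe's theorem, $|x_z|\le2/|\zeta|$ on this disk and $|x_z|^2\le8/r$ on the rest of the sphere. Hence $\|x_z\omega\|^2\le C\Area(\omega)/r$. Cauchy's estimate gives $|a_z|^2\le C\|\eta\|^2/r$. So $|F|\le C/r$ on surfaces of area one, and $1/r$ is integrable for the affine measure by Eskin-Masur~\cite{EMa}.

On each Teichm\"uller disk, $|F|$ is at most its average over circles. Both sides of this inequality have the same integral over $\M$, so equality holds. Thus $|F|$ is harmonic on each disk, which forces $F$ to be constant there. Since $\M$ has a dense orbit, $F$ is constant. It is nonzero for $z=z_0$, and the first claim follows. The second follows from the first, \eqref{E:proj}, and the bound on $\|x_{z_0}\omega\|$.
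\end{proof}

\section{Expansions at infinitely tall cylinders}

From now on the zeros and the Weierstrass points are \emph{marked}, and cylinders and saddle connections are taken relative to the marked points.

\begin{defn}
Take a horizontally periodic surface in $\M$. After a small imaginary rel deformation, the two ends of each horizontal saddle connection have equal velocities. The deformations in $\M$ that only twist and stretch the horizontal cylinders then form a plane containing rel. By Lemma~\ref{L:cyl} this plane is rational. So the complex modulus of a cylinder $e$ is
\[ m_e\alpha+m'_e\alpha'+\text{a real constant},\qquad \Im\alpha,\ \Im\alpha'>0, \]
where $m_e,m_e'$ are nonnegative integers and $\cC=\{e:m'_e=0\}$, $\cC'=\{e:m_e=0\}$ are nonempty and disjoint. We call this family a \emph{chamber}, and $\cC,\cC'$ its \emph{walls}. Imaginary rel collapses $\cC$ in one direction and $\cC'$ in the other.

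Put $q=e^{2\pi i\alpha}$ and $q'=e^{2\pi i\alpha'}$. The chamber is a plumbing family and extends to a family of stable pointed curves over the bidisk. The components at $q=q'=0$ are the \emph{vertices}, and the cylinders are the \emph{edges}. An edge $e$ of circumference $c_e$ gives a \emph{node} on each adjacent vertex, with local coordinate $E=\exp(\pm2\pi iu/c_e)$.
\end{defn}

Each vertex contains a marked point and has a velocity. Modulo $J$, the vertices and edges form a tree, which we root at a leaf. Leaves have velocity zero. A vertex that is not $J$-invariant is a sphere. This includes every vertex of nonzero velocity. We do not distinguish $b$ from $Jb$ when discussing the tree.

The annihilator of a core curve in $H_{id}$ is spanned by $\Im\omega$. So the cycles $\gamma$ with real period define proportional functionals on $H_{id}$, with ratios in $\bk$. We may therefore scale $\omega$ and $\eta$ so that, for all such cycles,
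\[ \textstyle\int_\gamma\omega\in\bk\quad\text{and}\quad\int_\gamma\eta=\big(\int_\gamma\omega\big)^\sigma. \]
Then $\eta$ is a constant combination of normalized differentials. So it extends holomorphically over the bidisk, and each of its absolute or relative periods is a real linear function of $\alpha,\alpha'$ plus a holomorphic function of $q,q'$ (see~\cite[Chapter III]{Fay}). On a vertex, $\rho$ is a meromorphic function whose value at the node $e$ is $\rho_e=c_e^\sigma/c_e$.

Let $\tau_1,\tau_2$ be the periods of $\omega,\eta$ on a cycle whose $\omega$-period is not real. Every absolute period of $\omega$ (resp.\ $\eta$) is a real affine function of $\tau_1$ (resp.\ $\tau_2$). With a dot denoting the rel derivative, $\dot\tau_1=0$ and $\dot\tau_2$ is a nonzero constant multiple of $\theta$.

As the heights tend to infinity, $r$ stays bounded below and $\|\eta\|^2\ge\sum\rho_e^2\Area(e)$. So Lemma~\ref{L:const} gives $\theta(0,0)\ne0$, and $\rho$ has a simple pole at each polar zero of each vertex. We call a vertex \emph{polar} if it contains a polar zero. Otherwise $\rho$ is constant on it, and we call it \emph{constant}.

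The linear parts of $\tau_1,\tau_2$ have the form $A\alpha+A'\alpha'$ and $A^\sigma\alpha+A'^\sigma\alpha'$. They are independent because $\theta(0,0)\neq0$. Write $\dot\alpha=1/\ell$ and $\dot\alpha'=1/\ell'$ with $\ell,\ell'\in\bk$. Independence says that
\[ x_\cC:=\ell^\sigma/\ell\quad\text{and}\quad x_{\cC'}:=\ell'^\sigma/\ell' \]
are different. So $\ell/\ell'$ is irrational, every modulus varies under rel, and adjacent vertices have different velocities. If $e\in\cC$ joins vertices of velocities $v,v'$, then $c_e\in\Q\,(v-v')\ell$, so
\begin{equation}\label{E:edge}
\rho_e=x_\cC\,(v-v')^\sigma/(v-v').
\end{equation}

Let $t=u(z_0)$ and $s=f(z_0)$. Subtracting real linear combinations of $\tau_1,\tau_2$ from them gives holomorphic functions $\tilde t,\tilde s$ on the bidisk. Note that $\dot{\tilde t}=1-\theta/\theta(0,0)$. By Lemma~\ref{L:Filip}, at every marked point
\begin{equation}\label{E:torsion}
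u(z)\equiv v_z\tilde t,\qquad f(z)\equiv v_z^\sigma\tilde s\qquad\text{modulo real affine functions of }\tau_1,\tau_2 .
\end{equation}

\begin{lemma}\label{L:mean}
Let $z$ be a marked point on a vertex of velocity $v$. For any other marked point $z'$ on that vertex, $f(z')-f(z)$ is constant. The mean of $f-f(z)-\rho_e(u-u(z))$ over a core curve of an adjacent cylinder $e$ is
\[ \rho_e\,v\,\tilde t-v^\sigma\tilde s+\text{a real constant}. \]
\end{lemma}
\begin{proof}
The fundamental group based at a Weierstrass point is generated by loops that $J$ reverses. On such a loop, the iterated integrals $\int f\,du$ and $\int u\,df$ are equal, so each is half the product of the two periods. By the composition rule, $\int f\,du$ on any based loop is a rational bilinear expression in the periods of $\omega$ and $\eta$. For a based loop around $e$, it differs from $\oint(f-\rho_eu)\,du$ by $c_ec_e^\sigma/2$. So the mean of $f-\rho_eu$ is a real polynomial in $\tau_1,\tau_2$.

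By \eqref{E:torsion}, both claims therefore hold up to a real polynomial in $\tau_1,\tau_2$. That polynomial is bounded near $q=q'=0$, so it is constant.
\end{proof}

Let $t_*$ and $s_*$ be the imaginary parts of $\tilde t(0,0)$ and $\tilde s(0,0)$. On a vertex, the function $\chi_e=f-f(z)-\rho_e(u-u(z))$ is holomorphic at the node $e$, and Lemma~\ref{L:mean} gives
\begin{equation}\label{E:zeroth}
\Im\chi_e(e)=\rho_e\,v\,t_*-v^\sigma s_* .
\end{equation}
Both sides vanish on a constant vertex.

\begin{lemma}\label{L:energy}
Polar vertices have nonzero velocity, and $(t_*,s_*)\ne(0,0)$. At most one wall contains an edge joining two constant vertices.
\end{lemma}
\begin{proof}
Suppose that \eqref{E:zeroth} vanishes at every node of a vertex. The periods of $\eta$ on the vertex are real, so $\Im(f-f(z))\,d\Re f$ is single-valued. Its integrals over the boundaries of the half-cylinders sum to zero. On such a boundary $\Im(f-f(z))=\Im\chi_e$ has mean zero, so the integral is minus the Dirichlet energy of $\Im\chi_e$. Hence each $\chi_e$ is constant, and so is the vertex. This proves the first sentence.

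If $e\in\cC$ joins two constant vertices, then \eqref{E:edge} and \eqref{E:zeroth} give $s_*=x_\cC t_*$. This cannot hold for both walls.
\end{proof}

\begin{defn}
Fix a wall $\cC$ and set $q'=0$. The components of the resulting curve are the \emph{pieces}. Each is a set of vertices plumbed along edges of $\cC$. Write $\tilde t=\sum t_mq^m$ and $\tilde s=\sum s_mq^m$. Let $\nu\le\infty$ be the least $m\ge1$ with $(t_m,s_m)\ne(0,0)$.

On a vertex $b$ with a marked point $z$, expand $f-f(z)=\sum_{m\ge0}q^mf_m$. For $m\geq 1$, $f_m$ is a meromorphic function on $b$ with poles only at nodes in $\cC$. The \emph{order} $\ord(b)$ is the least $m\ge1$ with $f_m\neq0$, and this $f_m$ is the \emph{leading term} $\varphi$ of $b$. For the order $m$ under discussion we write $\kappa=2\pi im/\ell$, so that the rel derivative of $q^m$ is $\kappa q^m$.
\end{defn}

Comparing Laurent series at the two ends of $e\in\cC$ gives the \emph{matching rule}. For $n>0$, the coefficient of $E^{-n}$ at order $m$ on one side is a nonzero multiple of the coefficient of $E^n$ at order $m-nm_e$ on the other. The rule applies to $f-\rho_eu$ and to any other function that is holomorphic on the cylinder and has such expansions.

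On a polar vertex $a$, let $k_e$ be the local degree of $\rho$ at the node $e$. The first nonconstant term of $f_0-\rho_eu$ is a multiple of $E^{k_e}$. On the neighbor $b$ it appears at order $k_em_e$ as a nonzero multiple of $e^{\lambda u}$, where
\begin{equation}\label{E:freq}
\lambda=\kappa/(v_b-v_a).
\end{equation}
We call this term the \emph{wave} from $a$, and $\lambda$ its \emph{frequency}.

An \emph{exponential} on a vertex is a nonzero meromorphic function $h$ with $Dh=\lambda h$ and $\lambda\ne0$. Since $d\log h=\lambda\omega$, it has a zero or a pole at every node and nowhere else.

The periods $y$ of $\eta$ satisfy $\ddot y=(\dot\theta/\theta)\dot y$. Let $R$ be the resulting function from Lemma~\ref{L:wave}. For a vertex of velocity $v$, put $G=R-v^2\rho$. By \eqref{E:local},
\begin{equation}\label{E:G}
dG=\big(\delta^2f-(\dot\theta/\theta)\,\delta f\big)\,\omega-2v\,d(\delta f)+v(\dot\theta/\theta)\,\eta .
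\end{equation}

\begin{lemma}\label{L:lead}
Let $b$ have velocity $v$ and finite order $m\le\nu$. Put $L=vt_m\rho-v^\sigma s_m$.
\begin{enumerate}
\item $\varphi$ vanishes at every marked point, $d\varphi=-\frac12\kappa t_m\eta$ at every zero of $\omega$, and the constant Laurent coefficient of $\varphi$ at a node is the value of $L$ there.
\item The terms of $G$ of order less than $m$ are constant on $b$. The term $\Gamma$ of order $m$ satisfies
\[ d\Gamma=\kappa^2(\varphi-L)\,\omega-2v\kappa\,d\varphi . \]
\item $d\Gamma$ vanishes at the zeros of $\omega$, and $\rho\,d\Gamma$ has no residues. If no polar vertex of the piece lies beyond $e$ in the tree, as seen from $b$, then $\Gamma$ has no pole at $e$.
\end{enumerate}
Moreover, every polar vertex has order at most $\nu$.
\end{lemma}
\begin{proof}
Part (1) is the coefficient of $q^m$ in Lemmas~\ref{L:mean} and~\ref{L:const}. For (2), expand \eqref{E:G}. By \eqref{E:torsion}, $f(z)$ may be replaced by $v^\sigma\tilde s$, and $\dot\theta/\theta=-\kappa^2t_mq^m+O(q^{m+1})$.

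By Lemma~\ref{L:const}, $2\dot a_z=(\dot\theta/\theta)a_z$, so \eqref{E:G} vanishes at each zero of velocity $v$. Applying this to every velocity shows that $\rho\,dR$ has no residues. It is therefore exact on the sphere, and so is $\rho\,dG$. Under the last hypothesis of (3), $G$ is holomorphic on the disk that $e$ cuts from the quotient of the piece, so its Laurent series has no negative part. This proves (3).

A polar vertex is a sphere on which $\eta$ is not a multiple of $\omega$, so $\rho_e$ takes at least two values. Hence $vt_\nu\rho_e-v^\sigma s_\nu\neq0$ at some node, and $f_\nu\ne0$ by Lemma~\ref{L:mean}.
\end{proof}

\begin{lemma}\label{L:active}
If an edge of $\cC$ meets a polar vertex, then $\nu<\infty$.
\end{lemma}
\begin{proof}
Suppose that $\nu=\infty$. Let $b$ be the polar vertex, $z$ a polar zero on it, and $Y$ its piece. Then $\theta$ and $a_z\ne0$ are constant. By \eqref{E:torsion}, the relative periods of $\eta$ on $Y$ are affine in the rel parameter $t$. Closed curves in $Y$ have real $\omega$-period. So the absolute periods of both forms on $Y$ are constant, and those of $\eta$ vanish whenever those of $\omega$ do.

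The projectivization of $\M$, together with the line spanned by $\eta$, is an algebraic surface. The curves with $q'=0$ lie in its boundary in the space of stable pointed curves with two lines of one-forms. So the family $(Y,\omega,\eta)$ is part of an algebraic family over a curve. Let $\Lambda$ be a smooth compact model of this curve, after stable reduction. The properties above persist by analytic continuation. Having constant periods, both forms extend as stable forms over all of $\Lambda$.

\step{Step 1: At no point of $\Lambda$ does $\omega$ vanish on the component containing $z$}

Otherwise let $B$ be the maximal connected union of components that contains $z$ and on which $\omega$ vanishes. It contains no pole of $\omega$. Closed curves near $B$ have $\omega$-period zero, so $u$ and $f$ are single-valued there. Normalize $u(z)=f(z)=0$.

On nearby fibers, $u$ presents a neighborhood of $B$ as a connected cover of a fixed disk, of degree $n$ say. The function $f$ is bounded on this neighborhood and tends to zero on $B$. By stability there are at least two critical points, hence at least two critical values. So $t$ has a limit $t_0$, and the critical values are $(v_{z'}-v_z)(t-t_0)$. Let $\epsilon=|t-t_0|$. At each critical point $f=O(\epsilon)$, since its value there is affine in $t$.

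Let $M$ be the maximum of $|f|$ on $|u|\le C\epsilon$, for a large fixed $C$. As $a_z$ is constant, $M\ge c\sqrt\epsilon$. Rescale $u$ by $t-t_0$. On each end of the cover, the Puiseux coefficients of $f$ with positive exponent are bounded, so the terms of $f/M$ with exponent greater than $1/2$ tend to zero. A subsequence of $f/M$ therefore converges to a nonzero meromorphic function of degree at most $n/2$ on a connected $n$-sheeted cover of $\C$. This function vanishes at all the critical points. They are simple, so there are at least $\max(n-1,2)>n/2$ of them. This is a contradiction.

\step{Step 2: Conclusion}

By Step 1, the Taylor coefficients of $\eta$ at $z$ in the coordinate $\zeta$ are bounded on $\Lambda$, hence constant. So $Tf+v_bDf$ depends only on $t$, near $z$ and therefore on all of $Y$. A neighbor $a$ of $b$ in $Y$ has finite order, because it receives a wave. For its leading term, $\kappa\varphi+(v_b-v_a)D\varphi$ is constant. By Lemma~\ref{L:lead}(1) this constant is zero and $\varphi$ vanishes at a marked point. But an exponential cannot vanish there.
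\end{proof}

\section{Standard vertices}

In the next two lemmas $\nu<\infty$, and $Y$ is a piece containing a polar vertex. Let $\mu\le\nu$ be the least order of a polar vertex of $Y$. The polar vertices of order $\mu$ are called \emph{minimal}.

\begin{lemma}\label{L:poles}
\leavevmode
\begin{enumerate}
\item Constant vertices of $Y$ have order at least $\mu/2$. If one has order $\mu/2$ and velocity zero, then its leading term is a sum of two exponentials of opposite frequencies, and its principal part at every node is a wave. In particular, all its neighbors have the same speed $|v|$.
\item On a minimal vertex, $\varphi$ has a pole of order at most $k_e$ at each node $e$. If $e$ leads to a polar vertex, the principal part is zero or is the wave from that vertex.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $w$ be a constant vertex of least order $m$, and suppose that $m\le\mu/2$. By the matching rule, each principal part of its leading term is a wave $AE^{-k}$ with $km_e=m$. A term $E^n$ with $n>0$ at such a node forces $\mu\le m+nm_e$. So $\varphi=AE^{-k}+O(E^k)$ there, and $\varphi=AE^{-k}+O(E^{k+1})$ if $m<\mu/2$. By Lemma~\ref{L:lead}(1), $\varphi$ vanishes at the other nodes and vanishes doubly at the zeros of $\omega$. In particular $D\varphi$ is holomorphic away from the nodes.

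Suppose that $w$ has velocity zero. The forms $\varphi\omega$ and $dD\varphi$ descend to the image of $w$ modulo $J$, which is a sphere. Their Wronskian $W$ is a cubic differential. It has order at least $-2$ at the nodes, vanishes doubly at the zeros of $\omega$, and has no other poles. So $W/\omega^2$ is a holomorphic one-form on a sphere, and $W=0$. Hence $D^2\varphi=\lambda^2\varphi$ for a constant $\lambda\ne0$. Write $\varphi=h_++h_-$ with $Dh_\pm=\pm\lambda h_\pm$. Both are nonzero, since $\varphi$ vanishes at a marked point. Thus every node is a pole and has a nonzero term $E^k$. In particular $m=\mu/2$.

Suppose that $w$ has nonzero velocity and $m<\mu/2$. Then $((D\varphi)^2-\varphi D^2\varphi)\,\omega$ is holomorphic on the sphere $w$, so it is zero. This makes $\varphi$ an exponential, which is impossible. This proves (1).

For (2), suppose that the pole at $e$ has order $n>0$, and let $a$ be the neighbor along $e$. The wave sent to $a$ shows that $\ord(a)\le k_em_e$. If $a$ is constant, then $nm_e\le\mu-\ord(a)\le\ord(a)$. If $a$ is polar, only its wave can arrive by order $\mu$, and $nm_e=\mu\le\ord(a)$. In both cases $n\le k_e$.
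\end{proof}

\begin{defn}
A minimal vertex is \emph{$\cC$-standard} if $\Gamma$ is constant on it.
\end{defn}

\begin{lemma}\label{L:standard}
A $\cC$-standard vertex has order $\nu$. If its velocity is $v$ and $x=v\rho/v^\sigma$, then
\[ \omega=v\sum_{j=1}^3\frac{r_j\,dx}{x-x_j},\qquad\varphi=\frac{v^\sigma c}{x-x_1},\qquad x_1=x_\cC,\qquad r_1=-2/\kappa, \]
where the $x_j$ are distinct and $c\neq0$. The constants $r_j,x_j,c$ are the same for all $\cC$-standard vertices of the chamber.

If the chamber contains both a standard vertex and a constant vertex of nonzero velocity, then $\bk=\Q(\sqrt5)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{L:lead}(2), $\omega=(2v/\kappa)\,d\varphi/(\varphi-L)$. At a pole of $\varphi$ this gives $c_e\in\Q\,v\ell$, that is, $x=x_\cC$. By Lemma~\ref{L:poles}(2), $\varphi\cdot(x-x_\cC)$ has no poles, so it is constant. The zeros of $\varphi$ are then simple, so $t_\mu\ne0$ and $\mu=\nu$. Substituting gives the formula for $\omega$, where $x_2,x_3$ are the roots of
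\[ (x-x_1)(t_\nu x-s_\nu)=c. \]
They are distinct because $\omega$ has simple poles.

Put $c_j=2\pi ir_j\in\bk$. Then $x_j=c_j^\sigma/c_j$ and $\sum c_j=0$. In particular $\sigma$ fixes no ratio $c_i/c_j$ with $i\neq j$. Integrate $\omega$ and $\eta$ from $x=\infty$ and compare with \eqref{E:zeroth}. This gives
\begin{equation}\label{E:logs}
\sum c_j\log|c_j|=-2\pi t_*,\qquad\sum c_jx_j\log|c_j|=-2\pi s_* .
\end{equation}
Label the roots so that $a=c_2/c_1>-1/2$. The first sum is $c_1(a\log|a|-(1+a)\log|1+a|)$, which is strictly monotone in $a$. So $a$, and with it every other constant, does not depend on the vertex.

If there is a constant vertex of nonzero velocity, then \eqref{E:zeroth} shows that $s_*/t_*$ is algebraic. By \eqref{E:logs}, $\log|c_2/c_1|/\log|c_3/c_1|$ is algebraic. By the Gelfond-Schneider theorem it is rational. So $\prod|c_j|^{n_j}=1$ for nonzero integers $n_j$ with sum zero. Relabel and change signs so that $n_2,n_3>0$. Then $a=c_2/c_1$ satisfies
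\[ a^{n_2}(1+a)^{n_3}=\pm1 . \]
The equation $|y|^{n_2}|1+y|^{n_3}=1$ has exactly two real solutions, and $\bk$ is totally real. So $a$ is quadratic. Both $a$ and $1+a$ are units, and comparing their norms shows that $a$ has discriminant $5$. Thus $\sqrt5\in\bk$ and $\sigma$ does not fix it. By the choice of $\sigma$, $\bk=\Q(\sqrt5)$.
\end{proof}

The edges over $x_j$ form the $j$th \emph{leg} of a standard vertex. The first leg lies in $\cC$, since $\varphi$ has poles there.

\begin{prop}\label{P:moving}
If alternative (4) of Theorem~\ref{T1} fails, then every constant vertex of every chamber has velocity zero.
\end{prop}
\begin{proof}
If $\omega$ and $\eta$ have no common zero on some surface, then all zeros are polar and there is nothing to prove. So assume that $\bk\ne\Q(\sqrt5)$.

Start from a generic point of the chamber. Follow imaginary rel in both directions until an edge at a polar vertex collapses. By Lemma~\ref{L:energy}, at most one wall is crossed on the way. If there is one, call it the middle wall. Its edges join constant vertices, and crossing it does not change the polar vertices or the cylinders adjacent to them. Let $\cC^\pm$ be the walls at the two ends. For each, $\nu<\infty$ by Lemma~\ref{L:active}.

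It suffices to find a standard vertex for one of $\cC^\pm$. By Lemma~\ref{L:standard}, its chamber then has no constant vertex of nonzero velocity. So there is no middle wall, and that chamber is the original one.

Remove the polar vertices from the tree. A remaining component that borders at least two of them is a \emph{bridge}. It may be a single open edge. A bridge is \emph{thin} if, for each of $\cC^+$ and $\cC^-$, all the polar vertices that it borders lie in one piece.

\step{Step 1: The leading term of a minimal vertex has no pole at an edge of a thin bridge}

The cylinders joining a thin bridge to polar vertices collapse at both ends, so their heights are not affine. Hence the middle wall exists and changes their boundaries. By Lemma~\ref{L:energy}, no edge of $\cC^\pm$ joins two constant vertices. So at each end these cylinders attach to a single constant vertex $w^\pm$ of the tree. Choose lifts with velocities $v_\pm$. Let the middle wall occur at time $0$ and the ends at times $y_\pm$. Computing heights at time $0$, each polar neighbor $a$ of $w^+$ satisfies
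\[ (v_+-v_a)\,y_+=(\pm v_--v_a)\,y_- . \]
So $v_a$ takes at most two values.

Suppose that the claim fails for $\cC^+$. Then $\ord(w^+)<\mu$, so the principal parts of the leading term $\varphi$ of $w^+$ are waves. They have at most two frequencies $\lambda_1\neq\lambda_2$. (If there is only one, take $\lambda_2=-\lambda_1$.) The form $\varphi\omega$ has no residues and descends to a sphere, so it equals $dH$ for a function $H$. The function $(D-\lambda_1)(D-\lambda_2)H$ has no poles, so it is constant. As $\varphi$ vanishes at a marked point, it is a sum of two exponentials. Only one of them is singular at any pole of $\varphi$, so $\lambda_1/\lambda_2<0$ and every node is a pole. Then every edge at $w^+$ lies in $\cC^+$, and the middle wall does not affect $w^+$. This is a contradiction. The same argument applies to $\cC^-$.

\step{Step 2: There is a standard vertex}

We claim that, for one of $\cC^\pm$, some piece $Y$ has polar vertices and each of them borders at most one bridge that is not thin. This is clear if there is at most one such bridge. Otherwise take one that is farthest from the root, and let $b$ be the polar vertex that it borders on the side of the root. For one of the two walls, another vertex bordering this bridge is not in the piece of $b$. Its piece has the required property.

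Consider a minimal vertex of $Y$, and let $N$ be its number of polar zeros, which is the degree of $\rho$. By Step 1 and Lemma~\ref{L:lead}(3), $\Gamma$ has at most one pole. Its order is at most $k_e\le N$. So $\Gamma$ is a polynomial of degree at most $N$ with $N$ critical points, and it is constant.
\end{proof}

\begin{ass}\label{A3}
Alternative (4) of Theorem~\ref{T1} fails. So constant vertices have velocity zero and are adjacent only to polar vertices. By Lemma~\ref{L:active}, $\nu<\infty$ for both walls of every chamber.
\end{ass}

\begin{prop}\label{P:main}
Every polar vertex is standard for both walls.
\end{prop}
\begin{proof}
The \emph{parent edge} of a polar vertex is the edge leading toward the root. In a piece $Y$ for $\cC$, at most one polar vertex $b$ has its parent edge outside $\cC$. We will prove the following claim, which also holds with the walls exchanged.

\emph{If all polar vertices of $Y$ other than $b$ are $\cC'$-standard, then all polar vertices of $Y$ are $\cC$-standard.}

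The other vertices of $Y$ are farther from the root than $b$. So, by induction from the leaves, the claim shows that each polar vertex is standard for any wall that does not contain its parent edge. The hypothesis of the claim then holds for every piece, and the proposition follows.

The first leg of a $\cC'$-standard vertex lies in $\cC'$. Index its other two legs by $A$ and $B$.

\step{Step 1: A minimal vertex that is $\cC'$-standard is $\cC$-standard}

By Lemma~\ref{L:poles}(2), $h=\varphi\cdot(x-x_A)(x-x_B)$ has at most simple poles, located at the zeros of $\omega$. Both $\omega$ and $\eta$ are pulled back by $x$, so Lemma~\ref{L:lead}(1) shows that $h/x$ has the same value at all these zeros. Hence $h$ is an affine function of $x$, and $\varphi$ and $d\Gamma$ are pulled back by $x$. A pole of $\Gamma$ would then have order exactly $k_e$ and give $\rho\,d\Gamma$ a residue. So $\Gamma$ is constant.

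\step{Step 2: $\mu=\nu$}

Suppose that $\mu<\nu$. By Step 1 and Lemma~\ref{L:standard}, $b$ exists and is the only minimal vertex. Let $v$ be its velocity, $N$ the degree of $\rho$ on it, and $\rho_*=x_\cC v^\sigma/v$. The leading term $\varphi$ of $b$ vanishes doubly at $N$ polar zeros, and it vanishes at the parent node. So it has degree greater than $2N$. By Lemma~\ref{L:poles}(2), its poles meet at least three fibers of $\rho$.

A pole at an edge to a constant vertex lies over $\rho_*$, by \eqref{E:edge}. Any other pole is the wave from a $\cC'$-standard vertex $a$ along a leg $j\in\{A,B\}$. That wave has frequency $1/(v_ar_j)$, so \eqref{E:freq} gives
\begin{equation}\label{E:leg}
v=v_a(1+\kappa r_j).
\end{equation}
Thus $j$ determines $v_a$, the frequency, and the value $\rho_j$ of $\rho$ at the pole. So $\rho_*,\rho_A,\rho_B$ are distinct, and each of their fibers contains a pole. If $x_j=x_\cC$, then \eqref{E:edge} would give $\rho_j=\rho_*$. Hence $x_A,x_B\ne x_\cC$. By \eqref{E:edge} again, no edge of $\cC$ joins a $\cC'$-standard vertex to a constant vertex. By Lemma~\ref{L:lead}(3), $\Gamma$ has no poles over $\rho_*$. At a wave from $a$, the principal part of $\Gamma$ is that of $\varphi$ times $-\kappa(v+v_a)$. This factor is nonzero because $\rho_j\neq\rho_*$.

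Put $y=\varphi\cdot(\rho-\rho_*)$. The functions $y\cdot(\rho-\rho_A)$ and $\int(\rho-\rho_A)\,d\Gamma$ have poles only over $\rho_B$. There, the principal parts of each are a fixed nonzero multiple of those of $\varphi$. The same holds with $A$ and $B$ exchanged. So there are nonzero constants $\beta_j$ with
\[ dy+\frac{y\,d\rho}{\rho-\rho_j}=\beta_j\,d\Gamma,\qquad j=A,B. \]
Necessarily $\beta_A\neq\beta_B$, and eliminating $d\Gamma$ gives
\[ \frac{dy}{y}=\frac{n_A\,d\rho}{\rho-\rho_A}+\frac{n_B\,d\rho}{\rho-\rho_B} \]
for constants $n_A,n_B$. Both are negative, since $y$ has poles in both fibers. So $y$ does not vanish at any node. But it vanishes at the parent node, a contradiction.

\step{Step 3: The vertex $b$ is $\cC$-standard}

All polar vertices of $Y$ are now minimal. By Step 1, those other than $b$ are standard for both walls. Their legs lie over $x_\cC$, $x_{\cC'}$, and a common third point.

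We first show that $\Gamma$ has no pole at an edge from $b$ to a constant vertex $w$. By Lemma~\ref{L:lead}(3), we may assume that an edge $e\in\cC$ joins $w$ to another polar vertex $a$. By \eqref{E:edge}, $e$ lies over $x_\cC$ on $a$, so the leading term of $a$ has a pole of order $k_e$ there. Hence
\begin{equation}\label{E:hub}
\nu\ge\ord(w)+k_em_e\ge2\ord(w).
\end{equation}
By Lemma~\ref{L:poles}(1), all neighbors of $w$ have the same speed. They therefore share the function $G$, whose terms of order less than $\nu$ are constant on each of them. By the matching rule, those terms have no poles on $w$, so they are constant on $w$. By the matching rule again, $\Gamma$ has no pole at the edge from $b$ to $w$.

By \eqref{E:leg}, a wave along the leg over $x_\cC$ has $v_a=-v$, so it gives no pole of $\Gamma$. The poles of $\Gamma$ thus come from the third leg and have a single frequency $\lambda$. Since $d\Gamma$ vanishes at the zeros of $\omega$, the function $D\Gamma-\lambda\Gamma$ has no poles and is constant. If $\Gamma$ were not constant, it would differ from an exponential by a constant. Then all circumferences at $b$ would be commensurable and all the $\rho_e$ equal. This is false on a polar vertex.
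\end{proof}

\section{Proof of Theorem~\ref{T1}}

If alternatives (1), (2) and (3) fail, then Assumptions~\ref{A1} and~\ref{A2} hold by Proposition~\ref{P:rank}, and $\M$ has dimension three by Lemma~\ref{L:rel}. Theorem~\ref{T1} is therefore a consequence of the following.

\begin{thm}
Under Assumptions~\ref{A1}, \ref{A2} and~\ref{A3}, the genus is two.
\end{thm}
\begin{proof}
Fix a chamber. By Proposition~\ref{P:main} and Lemma~\ref{L:standard}, there is one sphere $P=(\mathbb P^1,\sum r_j\,dx/(x-x_j))$ such that $x$ is a translation covering from each polar vertex of velocity $v$ to $vP$. Number the legs so that $x_1=x_\cC$ and $x_2=x_{\cC'}$.

\step{Step 1: These coverings extend across the first two legs}

Let $\xi=\exp(u/r_1)$, where $u$ is a flat coordinate on the first half-cylinder of $P$. At a node over $x_1$ of a vertex of velocity $v$, the first nonconstant term of $f_0-\rho_eu$ is $v^\sigma A\xi$ and the principal part of $\varphi$ is $v^\sigma B\xi^{-1}$. The nonzero constants $A,B$ depend on neither the vertex nor the node.

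Suppose that the edge leads to a polar vertex. By \eqref{E:freq} that vertex has velocity $-v$, and the edge lies in its first leg. If $\xi'$ is its coordinate, the matching rule reads
\begin{equation}\label{E:glue}
\xi\xi'=-q^\nu B/A.
\end{equation}
Suppose instead that the edge leads to a constant vertex $w$. By \eqref{E:hub} and Lemma~\ref{L:poles}(1), all edges at $w$ lie in first legs of vertices of velocity $\pm v$, and the leading term of $w$ is a sum of two exponentials. After multiplication by $q^{\nu/2}$, one of them continues $v^\sigma A\xi$ from every neighbor of velocity $v$. The other continues $-v^\sigma A\xi'$ from every neighbor of velocity $-v$. The matching rule again gives \eqref{E:glue}. The zeros of $\omega$ on $w$ are zeros of the leading term, so they satisfy $\xi=\xi'$.

In both cases the coverings extend to a map onto the surface obtained by plumbing $vP$ to $-vP$ by \eqref{E:glue}. This map is branched only over the points $\xi=\xi'$, which are fixed by the involution exchanging the two halves. The same applies to the second leg.

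\step{Step 2: The third leg meets neither wall}

Suppose that $e\in\cC$ lies in the third leg of a vertex of velocity $v$. By \eqref{E:edge}, its other end has velocity $v'\neq0$. By Step 1, $e$ lies in the third leg there too. Thus $\rho_e=x_3v^\sigma/v=x_3v'^\sigma/v'$, and \eqref{E:edge} gives $x_3=x_\cC$, which is false. The same applies to $\cC'$.

\step{Step 3: In some chamber the coverings extend across all three legs}

Start from a surface in the chamber with no vertical saddle connection. Follow imaginary rel in the direction that shrinks a cylinder $e$ of the third leg. Its height is locally a minimum of affine functions, hence concave, so $e$ collapses in finite time. Until then the surface is periodic with bounded circumferences, by Lemma~\ref{L:cyl}. So some cylinder always has height bounded below, and the limit surface is periodic too. The cylinder decomposition is combinatorially constant just before and just after any periodic time. Hence only finitely many walls are crossed.

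Cut along the core curves of the third leg, and set aside the constant vertices that become isolated. By Step 1, each remaining component covers a scaled copy of the surface formed by gluing $P$ to $-P$ along two legs. The covering is branched only over fixed points of the involution, which have velocity zero. It therefore persists under rel into the next chamber. There, each polar vertex covers a sphere with three nodes. This sphere agrees with the one given by Lemma~\ref{L:standard}, because $\eta$ is determined on a sphere by its residues. So the old third leg is a single leg in the new chamber. If it does not collapse at the next wall, it is again the third leg, and we repeat the argument.

We eventually reach a chamber in which this leg is a wall. There the inherited map extends across the other two legs, and Step 1 extends it across this one. Since $X$ is connected, all polar vertices have the same speed $|v|$. We obtain a translation covering from $X$ to the genus two surface formed by gluing $vP$ to $-vP$ along all three legs, branched only over Weierstrass points.

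This covering persists under rel and under $\GL(2,\R)$, so it exists on an open subset of $\M$. That subset contains a primitive surface. Hence the covering has degree one and $g=2$.
\end{proof}

\end{document}
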